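\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ind}{\mathbf 1}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\pr}[1]{\langle #1\rangle}
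\allowdisplaybreaks

\begin{document}
\title{KPZ universality for directed polymers at high temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the directed polymer on the one dimensional lattice in an arbitrary i.i.d.\ environment with an exponential moment. We prove that at every sufficiently small \emph{fixed} inverse temperature the free energy converges to the directed landscape. In particular $\log Z_n$ has Tracy--Widom fluctuations of order $n^{1/3}$, all its moments converge, and the endpoint fluctuates on the scale $n^{2/3}$. The result also covers $\beta=n^{-\alpha}$ for every $0<\alpha<1/4$, as conjectured by Alberts, Khanin and Quastel. The proof uses the convergence to the stochastic heat equation on finitely many scales, and reaches all larger scales by renormalization.
\end{abstract}

\section{Introduction}
Consider the discrete heat equation with multiplicative noise
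\[
u_{i+1}(k)=e^{\beta\xi_{i+1}(k)}\cdot\frac{u_i(k-1)+u_i(k+1)}2,\qquad i,k\in\Z,
\]
where $\beta>0$ and the $\xi_i(k)$ are i.i.d. Its fundamental solution is the partition function of the directed polymer,
\[
Z(i,k;j,l)=E\Big[\exp\Big(\beta\sum_{r=i+1}^j\xi_r(S_r)\Big)\ind\{S_j=l\}\,\Big|\,S_i=k\Big],
\]
where $S$ is a simple random walk. Put $Z_n=\sum_lZ(0,0;n,l)$. The polymer is expected to belong to the KPZ class for every $\beta>0$. This means that $\log Z_n$ should fluctuate on the scale $n^{1/3}$, the path on the scale $n^{2/3}$, and that the limit laws should not depend on the distribution of $\xi$.

Such results are known for exactly solvable weights, notably the log-gamma polymer \cite{Se,BCR,Zh}. For general weights the available limit theorems require $\beta$ to vanish with $n$. When $\beta$ is of order $n^{-1/4}$ the partition function converges to the solution of the stochastic heat equation. This was proved by Alberts, Khanin and Quastel \cite{AKQ} (see also \cite{CSZ}). Joseph \cite{Jo} deduced it, together with the convergence of moments, from an invariance principle for discrete heat equations, and recorded the exponents $1/3$ and $2/3$ at fixed $\beta$ as open problems. The logarithm of the continuum solution converges at large times to the universal objects of the KPZ class \cite{ACQ,QS,Vi,Wu}. The two limits, however, are taken one after the other. It was conjectured in \cite{AKQ0,AKQ} that Tracy--Widom fluctuations hold for $\beta=n^{-\alpha}$ whenever $0<\alpha<1/4$. Krishnan and Quastel \cite{KQ} proved this for weights which match enough moments of the log-gamma weights, and Ransford \cite{Ra} for general weights when $\alpha>1/5$. We recall that a later preprint of P.~Agarwal enlarges this range, though to our knowledge not to all $\alpha>0$.

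In this paper we treat general weights at a fixed small $\beta$, as well as the whole range $0<\alpha<1/4$. We show that the directed landscape is stable. If the polymer is close to it on one range of scales then, after an adjustment of three constants, it is closer on the next range.

Several ingredients are borrowed. Exchanging time slabs one at a time, and localizing the exchange near the maximizers, is the method of Dauvergne and Zhang \cite{DZ}. The use of thin slabs for smoothing inside an induction follows proofs of the Berry--Esseen bound \cite{Bo}. Our averaging over growing windows is modelled on the second order Boltzmann--Gibbs principle of \cite{GJ}, and the two-sided comparison with stationary profiles comes from \cite{BBS}. The propagation of tail bounds is in the spirit of \cite{GH}.

\subsection{Main results}
\begin{assumption}
The variables $\xi_i(k)$ are i.i.d.\ with mean $0$ and variance $1$, and $\E e^{c|\xi|}<\infty$ for some $c>0$.
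\end{assumption}
Write $\lambda(\beta)=\log\E e^{\beta\xi}$, and let $[x]$ be the even integer nearest to $x$. Given constants $F,\sigma,\chi$, define for $s<t$
\[
X^{(n)}_{s,t}(x,y)=\frac{\log Z\big([ns],[\chi n^{2/3}x];[nt],[\chi n^{2/3}y]\big)-F\cdot([nt]-[ns])}{\sigma n^{1/3}} .
\]
We denote by $\cL_{s,t}(x,y)$ the directed landscape of \cite{DOV}.

\begin{theorem}\label{thm:main}
There are $\beta_0>0$ and functions $F(\beta)\in\R$, $\sigma(\beta)>0$, $\chi(\beta)>0$ on $(0,\beta_0]$, depending only on the law of $\xi$, with the following property. For each fixed $\beta\in(0,\beta_0]$ we have $X^{(n)}\Rightarrow\cL$, uniformly on compact subsets of $\{s<t\}$. The same holds along any sequence $\beta_n\in[n^{-\alpha},\beta_0]$ with $\alpha<1/4$. Moreover, as $\beta\to0$,
\[
F(\beta)=\lambda(\beta)-\tfrac16\beta^4+o(\beta^4),\qquad\sigma(\beta)\sim2^{1/3}\beta^{4/3},\qquad\chi(\beta)\sim2^{2/3}\beta^{2/3}.
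\]
\end{theorem}

\begin{theorem}\label{thm:tw}
In the setting of Theorem \ref{thm:main} the following hold as $n\to\infty$ through even integers.
\begin{enumerate}
\item In distribution and with all moments,
\[
\frac{\log Z(0,0;n,0)-nF}{\sigma n^{1/3}}\to\mathrm{TW}_{\rm GUE},\qquad
\frac{\log Z_n-nF}{\sigma n^{1/3}}\to2^{-2/3}\,\mathrm{TW}_{\rm GOE}.
\]
In particular, at fixed $\beta$, $n^{-2/3}\mathrm{Var}\log Z_n$ has a positive finite limit.
\item The law of $S_n/(\chi n^{2/3})$ under the polymer measure converges in distribution to the point mass at the maximizer of $y\mapsto\cL_{0,1}(0,y)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The expansion of $F$ is due to Nakashima \cite{Na} under a concentration hypothesis. Our $\beta_0$ is not explicit, and the case of large $\beta$ remains open.
\end{remark}

We now fix notation. \emph{Data} are Borel functions $f:\R\to[-\infty,\infty)$ which are locally bounded above and have nonempty support $\{f>-\infty\}$. The restriction $f|_I$ equals $-\infty$ off $I$. For a kernel $X(x,y)$ put
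\[
fX(y)=\sup_x\{f(x)+X(x,y)\},\qquad\pr{f,X,g}=\sup_{x,y}\{f(x)+X(x,y)+g(y)\},
\]
and define $Xg$ and $XX'$ similarly. We call $\pr{f,X,g}$ a \emph{pairing}, and abbreviate $X_t=X_{0,t}$. To work \emph{in units of $s$} is to divide times, lengths and heights by $s$, $s^{2/3}$ and $s^{1/3}$. A \emph{dyadic} number is an integer power of $2$. Brownian motions have variance $2$ unless stated otherwise. Constants $c,C$ may change from line to line.

We use the following known facts.
\begin{enumerate}
\item[(L1)] \cite{DOV} The landscape has independent increments, satisfies $\cL_{r,t}=\cL_{r,s}\cL_{s,t}$, and has the usual scaling, translation, shear and reflection symmetries. For $y<y'$ the difference $\cL_t(x,y')-\cL_t(x,y)$ is nondecreasing in $x$. The supremum of $|\cL_1(x,y)+(x-y)^2|$ over a unit square exceeds $a$ with probability at most $Ce^{-ca^{3/2}}$.
\item[(L2)] \cite[Theorem 2.1]{BSS} Let $B^-,B$ be independent two-sided Brownian motions with drifts $a_-<a_+$, and let $B^+(y)=B^-(y)+\sup_{z\le y}(B-B^-)(z)$. Then $B^+$ has the increments of a Brownian motion with drift $a_+$, and the joint law of the increments of $(B^-,B^+)$ is preserved by $f\mapsto f\cL_t$. By the formula, the increments of $B^+$ to the left of a point are independent of those of $B^-$ to its right.
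\item[(L3)] Let $f$ be a two-sided Brownian motion plus a constant distributed according to Lebesgue measure. Then $h=f\cL_t$ has the same law, and given $h$ the function $f$ is distributed as $-((-h)\cL'_t)$, with $\cL'$ an independent landscape. Indeed, the time reversal of the stationary TASEP height function is its negative, and this identity passes to the limit by \cite{MQR,NQR}.
\item[(L4)] \cite[Theorem 1.3]{DZ} Suppose a field indexed by rational arguments has independent increments and satisfies the reverse triangle inequality. If each of its pairings with finitely supported data has the same law as for $\cL$, then it is a directed landscape.
\end{enumerate}

Section \ref{sec:comp} develops a first order expansion for models which are close to $\cL$. Section \ref{sec:ren} contains the renormalization step. Theorems \ref{thm:main} and \ref{thm:tw} are proved in Sections \ref{sec:main} and \ref{sec:tw}. The appendices contain two regularity estimates for $\cL$ and bounds for the polymer on the diffusive scale.

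\section{Comparison with the directed landscape}\label{sec:comp}
Let $\ep$ be a small power of $1/4$, and put
\[
\La=\log^2(1/\ep),\qquad\tau=\sqrt\ep,\qquad M=\text{the dyadic number nearest to }\exp(\La^{1/4}).
\]
Thus $\exp((\log\La)^C)=M^{o(1)}$ and $M^C=\ep^{-o(1)}$. We fix $b\in[\La^{10},2\La^{10}]$, and $R$ denotes a fixed large power of $\La$, chosen after Lemma \ref{lem:count}. A quantity is \emph{negligible}, written $\negl$, if it is $O(\ep^K)$ for every $K$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. All statements are for sufficiently small $\ep$, and are uniform over families for which the bounds in the hypotheses are uniform. Let
\[
\psi_a(d)=d^2\quad(|d|\le a),\qquad\psi_a(d)=2a|d|-a^2\quad(|d|>a).
\]

A \emph{model} with horizon $T\in[2,M]$ is a family of random kernels $X_{s,t}$, indexed by $s<t$ in $\tau\Z\cap[0,T]$, with the following properties.
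\begin{enumerate}
\item[(H1)] Disjoint time intervals are independent. The law is invariant under time shifts, translation in space by $b$, and reflection in space. (Reflection invariance is only needed for pairings with continuous data on intervals with endpoints in $b\Z$.)
\item[(H2)] W.o.p.\ $X_{r,t}=X_{r,s}X_{s,t}+\negl$ for all $r<s<t$ and $|x|,|y|\le\ep^{-2}$.
\item[(H3)] Let $\kappa=\La^{-1/5}$ and $v=(y-x)/s$. W.o.p., for all $s,x,y$,
\[
X_s(x,y)\le\La s^{1/3}+\ep^2|x|-(1-\kappa)s\,\psi_{\ep^{-1/3}}(v),
\]
and $X_s(x,y)\ge-\La s^{1/3}-(1+\kappa)sv^2$ if $|x|\le\ep^{-2}$ and $|v|\le\ep^{-1/3}$.
\item[(H4)] Let $s\in[\tau,T/2]$ be dyadic and work in units of $s$. There is a kernel $\tilde X$ such that w.o.p.\ $X_s=\tilde X+\negl$ on $\{|x|\le1/\ep,\ |x-y|\le\La^4\}$. The restrictions of $\tilde X$ to two sets of $x$ at distance at least $\La^9$ are independent.
\end{enumerate}

The landscape is a model. Property (H3) follows from (L1) and a union bound. For (H4), restrict Brownian last passage paths from $x$ to stay within $\La^9/3$ of $x$, take a joint subsequential limit at rational arguments, and extend it by upper limits. By the convergence of geodesics and their transversal bounds \cite[Theorem 1.1 and Section 12]{DOV}, the resulting kernel w.o.p.\ agrees \emph{exactly} with $\cL$ on the required set.

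For real random variables let $d(Y,Y')=\sup|\E\varphi(Y)-\E\varphi(Y')|$, the supremum being over $|\varphi|\le1$, $|\varphi'|\le1$. For two models and dyadic $s$ define, in units of $s$,
\[
e(s)=e(X,X';s)=\sup_{f,g}d\big(\pr{f,X_s,g},\pr{f,X'_s,g}\big),
\]
where $f,g$ are supported in a common interval of length $R$. We write $e^+$ if the length is $2R$. A model is \emph{close} if
\[
e(X,\cL;s)\le M\ep s^{-1/10}\qquad\text{for all dyadic }s\in[\tau,1].
\]
A \emph{test function} is a $1$-Lipschitz function bounded by a fixed power of $1/\ep$.

\subsection{Replacing one block}
Call $g$ \emph{tame} on an interval if $|g(y)-g(y')|\le\La^3(1+|y-y'|)$ there. Work in units of $s$, and let $g$ be supported and tame on an interval $W\subset[-1/\ep,1/\ep]$. By (H3), w.o.p.,
\begin{equation}\label{eq:local}
|X_sg-g|\le\La^7\text{ on }W,\quad\text{and only }|y-x|\le\La^4\text{ matters in }X_sg(x).
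\end{equation}

\begin{lemma}\label{lem:conf}
Let $\La\le n\le\ep^{-1/20}$ and $1/n\le t\le n$. Let $X$ be a concatenation of at most five independent models, of total duration $t$. W.o.p., maximizing paths with endpoints in $[-n,n]$ stay in $[-n^2,n^2]$. Moreover, for all $f$ supported in $[-n,n]$ and dyadic $\ell\in[\tau,n^{-10}]$, the profile $fX_t$ is tame on $[-n,n]$ in units of $\ell$.
\end{lemma}
\begin{proof}
Paths are defined on the grid $\tau\Z$ and are maximizing up to negligible errors. Let $I'\subset I$ be time intervals with $|I'|\ge|I|/4$, on which the path has mean speeds $v'$ and $v$, where $|v|\le\ep^{-1/3}/2$. Compare the lower bound in (H3) on $I$ with the upper bounds on the at most three pieces cut out by $I'$. This gives
\[
\min\{(v'-v)^2,\ep^{-2/3}\}\le C\kappa v^2+C\La|I|^{-2/3}.
\]
Hence the displacement $d(I)$, measured in units of $|I|$, satisfies
\[
d(I')\le(|I'|/|I|)^{1/3}(1+C\sqrt\kappa)\,d(I)+C\sqrt\La .
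\]
One application gives the first claim. Iterating with ratios in $[1/4,1/2]$ gives $d(I)\le Cn^{5/3}(|I|/t)^{1/4}+C\sqrt\La$, and the speeds remain in the allowed range. So $d(I)\le\La$ when $|I|=\ell$. By (H3), changing the last piece of the path so as to move its endpoint by at most $\ell^{2/3}$ costs at most $C\La^2\ell^{1/3}$. This is tameness.
\end{proof}

Fix a dyadic $s\in[\tau,T/2]$ and work in units of $s$. The intervals $[ib,(i+1)b]$ are called \emph{cells}. Given $f,g$, a cell is \emph{active} if the supremum of $f+g$ on it is at least $\sup(f+g)-b$. A \emph{cluster} is a maximal run of active cells. For an interval $I$ let $I^+$ and $I^\circ$ be its neighbourhoods of radius $b$ and $b/2$, and put
\begin{gather*}
d_I(f,g)=d\big(\pr{f|_I,X_s,g|_{I^+}},\pr{f|_I,X'_s,g|_{I^+}}\big),\\
\cG_I=\Big\{\sup_{I^+\setminus I}(f+g)\le\sup_I(f+g)-b/2\Big\}.
\end{gather*}
For a test function $\varphi$, the effect of replacing the block is
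\begin{equation}\label{eq:D}
D(f,g)=\E\varphi(\pr{f,X_s,g})-\E\varphi(\pr{f,X'_s,g}).
\end{equation}

\begin{lemma}\label{lem:block}
Let $f,g$ be supported in an interval $W\subset[-1/\ep,1/\ep]$ on which $g$ is tame. Then
\begin{enumerate}
\item $|D(f,g)|\le Cb\sum_I\ind_{\cG_I}d_I(f,g)+\negl$, where the sum is over clusters;
\item $|D(f,g)|\le\mathfrak n\,\ep^{-o(1)}e(s)+\negl$, where $\mathfrak n$ is the number of active cells.
\end{enumerate}
The roles of $f$ and $g$ can be exchanged.
\end{lemma}
\begin{proof}
By \eqref{eq:local} we may restrict $f$ to the active cells. The pairing is then $\max_iY_i$, where $Y_i$ is the supremum of $f+X_sg$ over cell $i$, and w.o.p.\ it lies in a deterministic interval $\mathcal I$ of length $b$. By (H4) we may take $(Y_i)$ to be $1$-dependent. Let $K,K'$ be the distribution functions of the maximum for the two models. Then $|D|\le\int_{\mathcal I}|K-K'|+\negl$. Conversely, for any two random variables the corresponding integral is at most $b$ times their distance $d$.

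Clusters which violate $\cG_I$ do not affect the maximum, and distinct clusters are independent. So $K$ is a product over clusters, and part 1 follows.

For part 2 fix $r\in\mathcal I$. Let $p_i=\P(Y_i>r)$, and define $p_i'$ likewise. Suppose first that $\sum(p_i+p_i')\ge4\La$. Then either $\sum|p_i-p_i'|\ge1$, or both $K(r)$ and $K'(r)$ are at most $e^{-\La/2}$. In both cases $|K-K'|(r)\le\sum|p_i-p_i'|+\negl$.

Otherwise there is a residue class $\mathcal C$ modulo $\lceil\La^2\rceil$ with $\sum_{\mathcal C}(p_i+p_i')\le4/\La$. By inclusion and exclusion,
\[
K(r)=\sum_{A\subset\mathcal C}(-1)^{|A|}\,\P\big(Y_i>r\text{ for }i\in A,\ Y_i\le r\text{ for }i\notin\mathcal C\big).
\]
The points of $\mathcal C\setminus A$ cut the line into independent stretches, so each term is a product of probabilities $w$, one for each stretch. Here $w\le\prod p_i$, the product being over the points of $\mathcal C$ inside the stretch. Telescoping the products, and using $\prod_{\mathcal C}(1+p_i+p_i')\le2$, we get
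\[
|K-K'|(r)\le2\sum_{\rm stretches}|w-w'|.
\]
Let $m=(\La/\log\La)^{1/2}$. Stretches containing more than $m$ points of $\mathcal C$ contribute $O((4/\La)^m)$, which is negligible. For any other stretch, $w$ is a signed sum of at most $2^m=\ep^{-o(1)}$ distribution functions of pairings whose data are supported in an interval of length $\La^{13}\le R$. Stretches without active cells have $w=w'$.

Over all $r$ and all residue classes, only $\mathfrak n\ep^{-o(1)}$ different pairings occur. Integration over $r\in\mathcal I$ completes the proof.
\end{proof}

\subsection{Crude bounds}
\begin{lemma}\label{lem:crude}
There is $c_0>0$ such that the following hold for a close model $X$. Let $n\in[\La,\ep^{-c_0}]$ be dyadic, let $t\le\min(n,T)$ be a positive multiple of $1/n$, and let $f,g$ be supported in $[-n,n]$.
\begin{enumerate}
\item For test functions $\varphi$, $\ |\E\varphi(\pr{f,X_t,g})-\E\varphi(\pr{f,\cL_t,g})|\le n^C\ep^{1-o(1)}$.
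\item There is a coupling in which $\sup_{[-n,n]}|fX_t-f\cL_t|\le\ep^{c_0}$ with probability at least $1-\ep^{c_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut $[0,t]$ into blocks of length $\ell$ and replace $X$ by $\cL$ one block at a time. Given the other blocks, the pairing equals $\pr{h,X_\ell,h'}$, where $h$ and $h'$ are the profiles grown from $f$ and $g$. By Lemma \ref{lem:conf} we may restrict them to $[-n^2,n^2]$, and at least one of them is tame there in units of $\ell$. Part 1 follows from Lemma \ref{lem:block}(2) with $\ell=n^{-20}$.

For part 2 take $k$ equally spaced points $y_j\in[-n,n]$, and a function $\Phi:\R^k\to[0,1]$ whose partial derivatives up to order four are at most $C\eta^{-4}$. Take $\ell$ of order $\ep^{1/4}$. When a block is replaced, the $j$th argument of $\Phi$ is $\pr{h,X_\ell,h_j'}$, with the same $h$ for every $j$. By \eqref{eq:local} it is within $\La^7\ell^{1/3}$ of $\sup(h+h_j')$. Expand $\Phi$ to third order around these values. Each monomial involves at most three pairings, and its expectation is an integral of their joint distribution function. At $(r,r+a,r+a')$ this function equals the distribution function at $r$ of the single pairing with terminal data $\max(h_1',h_2'-a,h_3'-a')$. So Lemma \ref{lem:block}(2) applies to it. Summing over the blocks,
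\[
\big|\E\Phi((fX_t(y_j))_j)-\E\Phi((f\cL_t(y_j))_j)\big|\le(kn/\eta)^C\big(\ell^{1/3}+\ell^{-2}\ep^{1-o(1)}\big).
\]
Let $k$ and $1/\eta$ be small powers of $1/\ep$, and apply this to mollified indicator functions. Strassen's theorem couples the two vectors to within a power of $\ep$. If $c_0$ is small, tameness extends the bound from the points $y_j$ to $[-n,n]$.
\end{proof}

The next lemma shows that active cells are rare.

\begin{lemma}\label{lem:count}
There is an absolute constant $C_1$ with the following property. Let $\La\le n\le M^{10}$, $t\in[1/n,n]$ and $\ell\in[\tau,n^{-20}]$. Let $g$ be supported in $[-n,n]$, let $J\subset[-n,n]$ be an interval of length $n^{-10}$, and let $f$ be arbitrary. In units of $\ell$, w.o.p.\ the function $f+\cL_tg$ comes within $2b$ of its supremum over $J$ in at most $\La^{C_1}$ cells of $J$. The same holds with a Brownian motion in place of $\cL_tg$, on any run of at most $1/\ep$ cells.
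\end{lemma}
\begin{proof}
Start with a Brownian motion $B$, and normalize $\sup_Jf=0$. Except with probability $e^{-1/\ep}$, the supremum of $f+B$ lies in $(r-1,r]$ for an integer $|r|\le\ep^{-2}$. Fix $r$. Let $E_i$ be the event that $f+B\le r$ before cell $i$ and $f+B>r-4b$ somewhere in cell $i$.

Let $j=\lceil\La^{20}\rceil$, and add to $B$ a function which rises linearly by $4b$ over the $j$ cells preceding cell $i$. This maps $E_i$ into the event $E_i'$ that $f+B$ first exceeds $r$ in one of the cells $i-j,\dots,i$. The shift has energy $O(\La^{-10})$, so $\P(E_i)\le2\P(E_i')+\negl$ by the Cameron--Martin formula. Thus $\sum_i\P(E_i)\le4j$, whatever the starting point. By the Markov property, more than $9ju$ of the $E_i$ occur with probability at most $2^{-u}$.

Take $u$ to be a large power of $\La$ and sum over $r$. The resulting probability is so small that Corollary \ref{cor:brown}, with $A=\La$, transfers the claim to $\cL_tg$.
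\end{proof}

We now fix $R=\La^{C_1+20}$.

\subsection{A first order expansion}
\begin{proposition}\label{prop:lin}
Let $X,X'$ be close models with horizon $M$, let $f,g$ be supported in $[-M^2,M^2]$, and let $\varphi$ be a test function. Partition $[0,t]\subset[0,M]$ into blocks $[t_i,t_{i+1}]$ with endpoints in $M^{-1}\Z$, and let $D_i$ be the function \eqref{eq:D} for the $i$th block. Then
\[
\E\varphi(\pr{f,X_t,g})-\E\varphi(\pr{f,X'_t,g})=\sum_i\E D_i\big(f\cL_{0,t_i},\,\cL_{t_{i+1},t}\,g\big)+O(\ep^{1+c}).
\]
\end{proposition}
\begin{proof}
By telescoping, the formula holds up to a negligible error with the profiles $fX_{0,t_i}$ and $X'_{t_{i+1},t}g$. All profiles may be restricted to $[-M^4,M^4]$. Couple them with the landscape profiles by Lemma \ref{lem:crude}(2). There are at most $M^2$ blocks, and $|D_i|\le\ep^{1-o(1)}$ by Lemma \ref{lem:crude}(1), so the failure of the couplings costs $O(\ep^{1+c})$. It remains to show that $D_i(h,h')$ changes by $O(\ep^{1+c})$ when deterministic data $h,h'$ in this window change by at most $\ep^{c_0}$.

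Let the block have length $s$, and let $\delta$ be a dyadic number of order $\ep^{c_1}$, with $c_1>0$ small. We first replace $X_s$ by $\cL_\delta X_{s-2\delta}\cL_\delta$, with independent factors. When the first slab of length $\delta$ is replaced, its data are $h$ and $X_{s-\delta}h'$. The latter is tame in units of $\delta$, and with probability $1-\ep^{c_0}$ it is within $\ep^{c_0}\le\delta^{1/3}$ of a landscape profile. By Lemma \ref{lem:count} the expected number of active cells is at most $M^C(1+\ep^{c_0}\delta^{-2/3})$. So, by Lemma \ref{lem:block}(2), the replacement costs at most $\delta^{1/3-1/10}\ep^{1-o(1)}$. The last slab is treated in the same way after conditioning on the first, and so is the model $X'$.

After these replacements $D_i(h,h')$ becomes $\E\bar D(h\cL_\delta,\cL_\delta h')$, where $\bar D$ is the function \eqref{eq:D} for the middle part and the profiles are restricted to $[-M^8,M^8]$. By Lemma \ref{lem:crude}(1), $|\bar D|\le\delta^{-C}\ep^{1-o(1)}$. By Theorem \ref{thm:reg}(1), the change in $h,h'$ alters the laws of the two profiles by at most $\delta^{-C}\ep^{c_0}$ in total variation. The total change is therefore at most $\ep^{1-o(1)}(\delta^{1/5}+\delta^{-C}\ep^{c_0})$. This is $O(\ep^{1+c})$ if $c_1$ is small.
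\end{proof}

\section{The renormalization step}\label{sec:ren}
For $\theta\in\R^3$ with $|\theta|\le\ep M^{1/100}$ let
\[
\cL^\theta_{s,t}=(1+\theta_1)\,\cL_{(1+\theta_2)s,(1+\theta_2)t}+\theta_0(t-s).
\]
This is a model. It is a landscape with a different centering and different units of height and length. The aim of this section is to prove the following theorem.

\begin{theorem}\label{thm:step}
Let $X$ be a model with horizon $M$ such that $e(X,\cL;s)\le\ep s^{-1/10}$ for dyadic $s\in[\tau,1]$. Then there is $\theta$ with $|\theta|\le\ep M^{1/100}$ such that
\[
e^+(X,\cL^\theta;s)\le\ep M^{1/50}s^{-1/5}\qquad\text{for dyadic }s\in[1,M].
\]
\end{theorem}

Until Section \ref{sec:theta}, $X$ and $X'$ are two close models with horizon $M$.

\subsection{Three local quantities}
We consider pairs of functions $(f,g)$ modulo $(f+a,g-a)$, $a\in\R$. Let $\nu$ be the measure under which the increments of $f$ and $g$ are independent two-sided Brownian motions, and the \emph{level} $(f+g)(0)$ is distributed according to Lebesgue measure.

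Let $h,\tilde h,h'$ be three functions. Later $h$ and $h'$ will be the data on the two sides of a unit block, and $\tilde h$ will be $h\cL_1$. Put
\[
U=\tilde h+h',\qquad V=\tilde h-h'.
\]
A cell is \emph{lit} if $h+h'\ge-b$ somewhere in it. For a run of cells $J$ let $K_J^X=\P(\pr{h|_J,X_1,h'|_{J^+}}\le0)$, with $h,h'$ fixed. Define
\[
\Psi^X_0=\frac12\,\ind_{\mathcal B}\sum_J\ind\{J\text{ is a maximal run of lit cells}\}\,K_J^X\,\ind\{U\le0\text{ on }[-2R,2R]\setminus J^\circ\}.
\]
The sum is over runs of length at most $R/2$ having $0$ as an endpoint, and $\mathcal B$ is the event that $|U|\le R^2$ and $|V-V(0)|\le R^2$ on $[-2R,2R]$. For $x\in b\Z$ let $\Psi_x^X$ be the translate of $\Psi_0^X$.

Let $O^X(\tilde h,h')$ be the expectation of $\Psi_0^X$ when $h=-\big((-\tilde h)|_{[-2R,2R]}\cL_1\big)$. Let $m^X$ be the image of the measure $O^Xd\nu$ under the map
\[
(u,u',v)=\big(-U(-2R),\,-U(2R),\,V(2R)-V(-2R)\big).
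\]
This is a finite measure on $[0,R^2]^2\times[-2R^2,2R^2]$. By reflection invariance it is symmetric under $(u,u',v)\mapsto(u',u,-v)$. The three quantities which govern the large scale behaviour of $X$ are
\[
\fc(X)=\int uu'\cdot\big(1,\ v^2,\ u^2+u'^2\big)\,dm^X\in\R^3.
\]
Write $\Psi_x$, $O$, $m$ for the differences between $X$ and $X'$, and put $\fc=|\fc(X)-\fc(X')|$ and $e=e(1)$. For fixed increments, the integral of $|\Psi_x|$ over the level is at most $\La^Ce$. Hence
\begin{equation}\label{eq:ce}
\|m\|_{TV}+\fc\le\La^Ce.
\end{equation}

For $R^5\le L\le M$ let $O_L$ be the conditional expectation under $\nu$ of
\[
O\cdot\ind\{U\le0\text{ on }[-L,L]\setminus[-2R,2R]\},
\]
given $(U,V)$ outside $(-L,L)$.

\begin{lemma}\label{lem:decay}
On the event $|V(L)-V(-L)|\le\La\sqrt L$ we have
\[
|O_L|\le\La^C\big(\fc L^{-3/2}+eL^{-3}\big),
\]
and $O_L$ is negligible unless $|U(\pm L)|\le\La\sqrt L$.
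\end{lemma}
\begin{proof}
The processes $U,V$ are independent Brownian motions of variance $4$. Let $q_t$ be their transition density, and let $k_t(a,u)=q_t(a-u)-q_t(a+u)$. Put $a=-U(-L)$, $a'=-U(L)$, $w=V(L)-V(-L)$ and $L'=L-2R$. Then $O_L$ vanishes unless $a,a'\ge0$, and in that case
\[
O_L=\int\frac{k_{L'}(a,u)\,k_{L'}(a',u')\,q_{2L'}(w-v)}{q_{2L}(a-a')\,q_{2L}(w)}\,m(du\,du'\,dv).
\]
For $j\le5$, the derivatives of order $j$ of the integrand in $(u,u',v)$ are bounded by
\[
\La^CL^{-(1+j)/2}\exp\big(-c(a+a')^2/L\big).
\]
The integrand is odd in $u$ and in $u'$. Its Taylor polynomial of degree four therefore contains only the monomials $uu'$, $uu'v$, $uu'v^2$, $u^3u'$ and $uu'^3$. By symmetry the second of these integrates to $0$, and the last two have equal integrals. So the polynomial contributes at most $\La^C\fc L^{-3/2}$. By \eqref{eq:ce} the remainder contributes at most $\La^CeL^{-3}$. The Gaussian factor gives the last claim.
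\end{proof}

\subsection{Contraction for Brownian data}
In units of $Q$ define
\[
\bar e(Q)=\sup_I\E\big[\ind_{\cG_I}d_I(f,g)\big],
\]
where $f,g$ are independent Brownian motions and $I$ ranges over intervals with $b\le|I|\le R/2$. Clearly $\bar e(Q)\le e(Q)$.

\begin{proposition}\label{prop:brown}
For dyadic $Q\in[R^{10},M]$,
\[
\bar e(Q)\le\La^C\big(Q^{2/3}\fc+Q^{-1/3}e\big)+\ep^{1+c}.
\]
\end{proposition}
\begin{proof}
Fix $I$. We return to the original units, so that $I^+$ and $I^\circ$ now have margins $bQ^{2/3}$ and $bQ^{2/3}/2$. By translation we may assume that $0\in I$.

\smallskip\noindent\textbf{Step 1: Expansion in unit blocks.}
W.o.p.\ $f$ and $g$ are tame in units of $Q$. On $\cG_I$ we may then replace $f|_I$ by $f|_{I^+}$ in $d_I$. Choose a nearly optimal $\varphi$ measurably in $(f,g)$, and apply Proposition \ref{prop:lin} with the blocks $[t,t+1]$.

For such a block let $h=f\cL_{0,t}$, $\tilde h=f\cL_{0,t+1}$ and $h'=\cL_{t+1,Q}g$, with the untruncated $f,g$. By tameness these agree near $I^\circ$ with the profiles grown from the truncated data. Also, on $\cG_I$,
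\begin{equation}\label{eq:deep}
h+h'\le\sup_{I^\circ}(h+h')-\tfrac13bQ^{1/3}
\end{equation}
at all points whose distance from $I$ is between $\La^5Q^{2/3}$ and $\frac34bQ^{2/3}$.

Let $K^X=\P(\pr{h|_{I^\circ},X_1,h'|_{I^+}}\le0)$, with $h,h'$ fixed. Write the expectation of $\varphi$ as an integral of $\varphi'$ against a distribution function, and absorb the variable of integration into the level of $(f,g)$. We obtain
\begin{equation}\label{eq:step1}
\E[\ind_{\cG_I}d_I]=Q^{-1/3}\sum_{t=0}^{Q-1}\E_\nu\big[\Theta\cdot(K^X-K^{X'})\big]+O(\ep^{1+c}).
\end{equation}
Here $\Theta$ is a function of $(f,g)$ on $I^+$ with $|\Theta|\le1$, which vanishes off $\cG_I$. We may also assume that it vanishes when the level is outside $[-M,M]$. Because of this, events of negligible probability for the increments contribute negligibly in all that follows.

\smallskip\noindent\textbf{Step 2: Localization.}
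We claim that in \eqref{eq:step1} we may replace $K^X-K^{X'}$ by
\begin{equation}\label{eq:step2}
\sum_x\Psi_x\cdot\ind\{U\le0\text{ on }I^\circ\setminus[x-2R,x+2R]\},
\end{equation}
where $x$ runs over the points of $b\Z$ within $bQ^{2/3}/4$ of $I$.

If $\sup_{I^\circ}(h+h')>b$, both expressions are negligible by \eqref{eq:local}. Otherwise, by \eqref{eq:deep} and Lemma \ref{lem:count}, there are at most $\La^{C_1}$ lit cells in $I^\circ$, all well inside the range of $x$. By \eqref{eq:local} and (H4), $K^X=\prod_JK_J^X$, the product being over maximal runs of lit cells, up to an error whose integral over the level is negligible. Hence
\[
K^X-K^{X'}=\sum_J(K_J^X-K_J^{X'})\prod_{J'<J}K_{J'}^X\prod_{J'>J}K_{J'}^{X'} .
\]
Apply Theorem \ref{thm:reg}(1) to data which differ by a constant $\eta$. It shows that the landscape pairing on $J'$ falls in a given interval of length $\eta$ with probability at most $\La^C\eta+\negl$. Since the models are close, $K_{J'}^X$ and $K_{J'}^{X'}$ are within $\ep^{1/3}$ of $K_{J'}^{\cL}$. Replacing them by $K_{J'}^\cL$ therefore changes \eqref{eq:step1} by at most $M^C\ep^{4/3}$.

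By \eqref{eq:local} and (H4) again,
\[
\prod_{J'\ne J}K_{J'}^\cL=\P(U\le0\text{ on }I^\circ\setminus J^\circ\mid h,h')+\negl .
\]
Each run is counted once at each of its two endpoints, and the event $\mathcal B$ holds by tameness. This proves the claim.

\smallskip\noindent\textbf{Step 3: Averaging over growing windows.}
Fix $t$ and $x$. By (L3) the pair $(\tilde h,h')$ has law $\nu$, and we may generate the other functions from it by
\[
h=-((-\tilde h)\cL_1'),\qquad f(z)=\min_y\{h(y)-a_z(y)\},\qquad g(z)=\min_y\{h'(y)-a_z'(y)\}.
\]
Here $\cL_1'$, $a$ and $a'$ are independent landscape increments of durations $1$, $t$ and $Q-1-t$, also independent of $(\tilde h,h')$.

For $L=2^jR^5\le Q^{2/3}$, $j\ge0$, put
\[
Y_L=O_L\cdot\ind\{U\le0\text{ on }I^\circ\setminus[x-L,x+L]\},
\]
with $O_L$ centered at $x$. For $L=R^5/2$ let $Y_L$ be the summand in \eqref{eq:step2}. Let $\Theta_L$ be the value of $\Theta$ when the two minima above are restricted to $|y-x|\ge4L$; set $\Theta_L=0$ if $t=0$ or $t=Q-1$.

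W.o.p.\ $\Theta_L$ depends only on $a$, on $a'$, and on the parts of $\tilde h,h',\cL_1'$ at distance at least $2L$ from $x$. The Markov property of Brownian motion therefore gives $\E_\nu[\Theta_L(Y_L-Y_{2L})]=\negl$. For the first value of $L$ we also use (H4), to average over $\cL_1'$ near $x$. Consequently
\begin{equation}\label{eq:step3}
\big|\E_\nu[\Theta(Y_L-Y_{2L})]\big|\le2\,\E_\nu\big[|Y_L|+|Y_{2L}|;\ \Theta\ne\Theta_L\big]+\negl .
\end{equation}

Let $\mathcal E$ be the event that
\[
U(x\pm(4L+y))-U(x\pm4L)\le\La^C\sqrt L\qquad\text{for }0\le y\le Q^{2/3}\text{ and both signs.}
\]
Let $\mathcal F$ be the event that, for some $z\in I^+$, one of the two minima is attained within $4L$ of $x$ (the sure event if $t=0$ or $t=Q-1$). Neither event depends on the level. Integrate first over the level and use Lemma \ref{lem:decay}. This bounds \eqref{eq:step3} by
\begin{equation}\label{eq:weight}
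\La^C\big(\fc L^{-1}+eL^{-5/2}\big)\,\P(\mathcal E\cap\mathcal F)+\negl .
\end{equation}
For the last value of $L$, the term $\E_\nu[\Theta Y_L]$ obeys the same bound without $\mathcal F$.

\smallskip\noindent\textbf{Step 4: A non-collision estimate.}
With $t_*=\min(t,Q-1-t)$ we claim that
\begin{equation}\label{eq:three}
\P(\mathcal E\cap\mathcal F)\le\La^C\frac L{Q^{2/3}}\min\big(1,\,L^2t_*^{-4/3}\big).
\end{equation}
The reflection principle gives $\P(\mathcal E)\le\La^CLQ^{-2/3}$. So we may assume that $t_*^{2/3}\ge\La^{30}L$. We treat the minimum defining $f$; the other one is handled by exchanging $\tilde h$ and $h'$.

By tameness, only $z$ with $|z-x|\le\La^5t^{2/3}$ are relevant. Take an independent pair as in (L2) with drifts $\mp\La^6t^{-1/3}$, evolve it by the kernel $a$, and call the result $(B^-,B^+)$. For $|y-x|\le t^{2/3}$, w.o.p.\ the maximizer defining $B^-(y)$ lies to the left of all relevant $z$, and the one defining $B^+(y)$ lies to their right. By (L1), on this interval the increments of $a_z$ lie between those of $B^-$ and those of $B^+$.

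Suppose that $h-a_z$ is minimized within $4L$ of $x$ and that $\mathcal E$ holds. Recall that $|h-\tilde h|\le\La^7$. Let $\rho=\La^{-20}t^{2/3}$, and let $\Delta$ denote the increment from $x+4L$ to $x+4L+y$. Then w.o.p.
\[
\Delta B^--\La^C\sqrt L\ \le\ \Delta\tilde h\ \le\ -\Delta h'+\La^C\sqrt L\qquad\text{for }0\le y\le\rho .
\]
Thus three independent Brownian motions, started $\La^C\sqrt L$ apart, do not collide for time $\rho$. Removing the drift of $B^-$ on this interval costs a density which is w.o.p.\ at most $2$. By the Karlin--McGregor formula the probability is at most $\La^C(L/\rho)^{3/2}$. Next, w.o.p.\ $\mathcal E$ forces the increments of $U$ from $y=\rho$ up to $y=Q^{2/3}$ to stay below $\La^C\sqrt\rho$. This costs an independent factor $\La^C(\rho/Q^{2/3})^{1/2}$.

The same argument applies to the left of $x$, with $B^+$ in place of $B^-$. By the last statement in (L2) the two sides are independent. The product of the bounds is $\La^CL^3\rho^{-2}Q^{-2/3}$, which proves \eqref{eq:three}.

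\smallskip\noindent\textbf{Step 5: Summation.}
There are at most $RQ^{2/3}$ values of $x$, and $\sum_t\min(1,L^2t_*^{-4/3})\le CL^{3/2}$. For the last value of $L$ the minimum is of order $1$ for every $t$, so the final term is covered as well. By \eqref{eq:weight} and \eqref{eq:three}, the main term of \eqref{eq:step1} is at most
\[
\La^CQ^{-1/3}\sum_L\big(\fc L^{-1}+eL^{-5/2}\big)L^{5/2}+O(\ep^{1+c})\le\La^C\big(Q^{2/3}\fc+Q^{-1/3}e\big)+O(\ep^{1+c}).\qedhere
\]
\end{proof}

\subsection{Contraction for general data}
Let $\delta$ be the dyadic number nearest to $R^{-500}$, let $\ell=\delta^{20}$, and put $e_*=\max_{\ell\le s\le1}e(s)$.

\begin{proposition}\label{prop:contr}
For dyadic $s\in[1,M]$,
\[
e^+(s)\le M^{o(1)}\big(s^{2/3}\fc+s^{-1/5}e_*\big)+\ep^{1+c}.
\]
\end{proposition}
\begin{proof}
Work in units of $s$. By translation we may assume that $f,g$ are supported in $[-2R,2R]$. Apply Proposition \ref{prop:lin} with two end blocks of length $\delta$ and middle blocks of length $\ell$. By Lemma \ref{lem:conf} we may restrict all profiles to $[-R^3,R^3]$. By Lemma \ref{lem:count}, w.o.p.\ every cluster has length at most $R/2$ in the units of its block, and an end block has at most $R^{36}$ clusters. So, by Lemma \ref{lem:block}(1), the two end blocks contribute at most
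\[
CbR^{36}\delta^{1/3}e(\delta s)\le\delta^{1/4}e(\delta s).
\]

For the middle blocks we bound the sum over clusters in Lemma \ref{lem:block}(1) by the sum over all runs $I$ of length at most $R/2$. Altogether there are at most $\ell^{-C}$ of them. The function $\ind_{\cG_I}d_I$ is at most $e(\ell s)$. It depends only on the increments on $I^+$ of two independent landscape profiles, each of age at least $\delta$. Apply Corollary \ref{cor:brown} to both profiles, with $n=1/\delta$ and $A=\log^2n$. Since $\ell^{-C}e^{-A}\le\ell$, we obtain
\begin{equation}\label{eq:rec}
e^+(s)\le\delta^{1/4}e(\delta s)+\ell\,e(\ell s)+\exp\big((\log\La)^C\big)\,\bar e(\ell s)+\ep^{1+c}.
\end{equation}

If $s\le\delta^{-21}$, use $\bar e\le e$ and iterate \eqref{eq:rec} at most $21$ times. This gives $e^+(s)\le M^{o(1)}(e_*+\ep^{1+c})$, which is the claim in this range. For larger $s$, insert Proposition \ref{prop:brown} into \eqref{eq:rec} and use induction on $s$. The induction closes because $\delta^{1/4-1/5}+\ell^{4/5}\le1/2$.
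\end{proof}

\subsection{Choosing the constants}\label{sec:theta}
\begin{lemma}\label{lem:theta}
For $\theta,\theta'$ of size at most $\sqrt\ep$ we have
\begin{align*}
e^+(\cL^\theta,\cL^{\theta'};s)&\le\La^C|\theta-\theta'|+\negl&&(s\le1),\\
|\theta-\theta'|&\le\La^Ce(\cL^\theta,\cL^{\theta'};s)+\negl&&(1\le s\le M).
\end{align*}
\end{lemma}
\begin{proof}
In units of $s$, the variable $\cL_s^\theta(0,y)$ is distributed as
\[
(1+\theta_1)\big[(1+\theta_2)^{1/3}\,\mathrm{TW}_{\rm GUE}-y^2/(1+\theta_2)\big]+\theta_0s^{2/3}.
\]
Its variance, and its means at $y=0$ and $y=1$, determine $\theta$ in a Lipschitz way. This gives the second bound.

In the first bound the dependence on $\theta_0,\theta_1$ is clear, as w.o.p.\ $|\cL|\le\La^C$ on the window. We must show that $p(t)=\E\varphi(\pr{f,\cL_t,g})$ is $\La^C$-Lipschitz near $t=1$, up to a negligible error. Let $P_t$ be the Markov operator of $h\mapsto(h\cL_t)|_{[-R^3,R^3]}$, acting on data supported in this interval. By the modulus of continuity of $\cL$ \cite[Proposition 10.5]{DOV}, increasing a time of order one by $\eta$ changes the profile w.o.p.\ by at most $\La^C\eta^{3/10}$. By Theorem \ref{thm:reg}(1), the operator $(P_{t/8+\eta}-P_{t/8})P_{t/8}$ on bounded functions therefore has norm at most $\La^C\eta^{3/10}+\negl$.

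Apply the fourth power of this operator to $h\mapsto\varphi(\sup(h+g))$. Since geodesics stay in the window w.o.p., the result at $f$ is the fourth difference of $p$ with step $\eta$, up to a negligible error. So the fourth modulus of smoothness of $p$ on $[1/2,2]$ satisfies $\omega_4(\eta)\le\La^C\eta^{6/5}+\negl$. Marchaud's inequality
\[
\omega_1(\eta)\le C\eta\Big(\|p\|_\infty+\int_\eta^1\omega_4(u)u^{-2}du\Big)
\]
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Let $r=\ep M^{1/100}$. For $|\theta|\le r$ the model $\cL^\theta$ is close, by Lemma \ref{lem:theta}. The map $G(\theta)=\fc(\cL^\theta)$ is continuous by dominated convergence. Apply Proposition \ref{prop:contr} to the pair $\cL^\theta,\cL^{\theta'}$, with $s$ of order $M^{1/200}$. By Lemma \ref{lem:theta},
\[
|\theta-\theta'|\le M^{o(1)}\big(s^{2/3}|G(\theta)-G(\theta')|+s^{-1/5}|\theta-\theta'|\big)+\ep^{1+c}.
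\]
Hence $|G(\theta)-G(\theta')|\ge\ep M^{1/200}$ whenever $|\theta-\theta'|=r$.

It follows that the homotopy
\[
G\Big(\frac\theta{1+u}\Big)-G\Big(\frac{-u\theta}{1+u}\Big),\qquad0\le u\le1,
\]
does not vanish on the sphere $|\theta|=r$. At $u=1$ it is an odd map, so by Borsuk's theorem $G-G(0)$ has nonzero degree. The image of $G$ thus contains the open ball of radius $\ep M^{1/200}$ around $G(0)$. By \eqref{eq:ce}, $|\fc(X)-G(0)|\le\La^C\ep$. So there is $\theta$ with $|\theta|\le r$ and $\fc(\cL^\theta)=\fc(X)$.

Now apply Proposition \ref{prop:contr} to $X$ and $\cL^\theta$. Here $\fc=0$ and $e_*\le\La^Cr$, and the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Let $n_\beta=4\lceil\beta^{-4}\rceil$. For integers $l<m$ put
\[
\sZ_{l,m}(x,y)=\tfrac12\sqrt{n_\beta}\,e^{-(m-l)n_\beta\lambda(\beta)}\,Z\big(ln_\beta,[x\sqrt{n_\beta}];mn_\beta,[y\sqrt{n_\beta}]\big).
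\]
These kernels compose by integration over the middle variable. In this section $\pi=(v,\sigma,\chi)$ denotes a triple near $\pi_0=(-2/3,2,2)$, and
\[
\cH_m(x,y)=\frac{\log\sZ_{0,m}(\chi m^{2/3}x,\chi m^{2/3}y)-vm}{\sigma m^{1/3}} .
\]
Let $\cH_m^L$ be the same quantity for the paths which leave $[x-L,x+L]$ in these units. Let $X^{\pi,N}$ be the field $\log\sZ$, centered and scaled in this way with time unit $N$. The \emph{distance at scale $m$} between two triples is $m^{2/3}|v-v'|+|\sigma-\sigma'|+|\chi-\chi'|$.

\subsection{Propagation of tail bounds}
We say that \emph{(T) holds at scale $m$} for $(\pi,\La)$ if, for all unit squares $\sQ$ and all $L\ge0$,
\begin{align*}
&\E\exp\sup_\sQ\big(\cH_m+\psi_\La(y-x)\big)\le K_1,\tag{T1}\\
&\E\exp\sup_\sQ\big(-\cH_m-(y-x)^2\big)\le K_1\quad\text{if }\sQ\subset\{|y-x|\le\La\},\tag{T2}\\
&\E\exp\sup_\sQ\cH_m^L\le K_2e^{-L}.\tag{T3}
\end{align*}
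The constant $K_1$ is chosen large, then $K_2$ is chosen large, and finally $\ep$ is taken small.

\begin{lemma}\label{lem:model}
Let $N$ and $T\in[2,M]$ be dyadic, with $\log N\ge\La^{5/8}$. Suppose that at each dyadic scale $m\in[\ep N,TN/2]$, (T) holds for some $\La'\in[0.99\La,\La]$ and some triple within $\sqrt\ep$ of $\pi$ at that scale.
\begin{enumerate}
\item $X^{\pi,N}$ is a model with horizon $T$.
\item If this model is close, then (T) holds at scale $TN$ for $(\pi,\La)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Part 1.} Property (H1) holds if $b$ is a multiple of the lattice spacing. Negative powers of $N$ are negligible, so (H2) follows from Lemma \ref{lem:comp}.

For (H3) we measure time in units of $N$. By (T) and a union bound, w.o.p.\ every block of dyadic length $u\in[\ep,T/2]$ satisfies, in its own units,
\[
X\le\La^{3/4}+\ep^4|x|-(1-C\sqrt\ep)\psi_{\La'}(y-x).
\]
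It also satisfies $X\ge-\La^{3/4}-(y-x)^2$ for $|y-x|\le\La/2$ and $|x|\le\ep^{-4}$. Given $s$ and a speed $w$, take the largest dyadic $u\in[\ep,s/2]$ with $|w|u^{1/3}\le\La/4$, or $u=\ep$ if there is none. Cut $[0,s]$ into blocks of length $u$ and distinct shorter dyadic blocks. For the lower bound follow the straight line. For the upper bound use convexity of $\psi$; the integrations over the intermediate points cost only logarithmic terms divided by $N^{1/3}$. The accumulated error is $C\La^{3/4}su^{-2/3}$. By the choice of $u$ this is at most $C\La^{3/4}s^{1/3}+C\La^{-1/4}s\psi_{\ep^{-1/3}}(w)$, which proves (H3).

For (H4), let $\tilde X$ be defined by the paths which stay within $\La^9/3$ of $x$. By (T3), w.o.p.\ the remaining paths have free energy at most $-\La^9/4$. By (H3) the total is at least $-2\La^8$.

\emph{Part 2.} Let $m=TN$. The discrepancies between the triples change the exponents below by factors $1+O(\sqrt\ep)$, and the parabolas by $O(\sqrt\ep\La(1+|y-x|))$. Each estimate has room for this, so we suppress them.

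\emph{(T1).} Cut at time $m/2$, split the integral into unit intervals in units of $m/2$, and use $(\sum a_j)^p\le\sum a_j^p$ with $p=1/(\sigma(m/2)^{1/3})\le1$. Let $d$ be the value of $|y-x|$ at the centre of $\sQ$. Independence and convexity give
\[
\E\exp\Big(2^{1/3}\sup_\sQ\big(\cH_m+\psi_{2^{1/3}\La'}(y-x)\big)\Big)\le CK_1^2\big(1+d\,\ind\{d>1.2\La\}\big).
\]
If $d\ge1.1\La$ then $\psi_{2^{1/3}\La'}-\psi_\La\ge c\La d$ on $\sQ$, and (T1) follows. If $d<1.1\La$, the display shows that the variable in (T1) is uniformly integrable. On $\sQ$ the function $\psi_\La(y-x)$ is within $1$ of an affine function, so the supremum in (T1) is within $1$ of a pairing. By Lemma \ref{lem:crude}(1) and (L1), the expectation is at most an absolute constant plus $o(1)$. This is below $K_1$.

\emph{(T2).} Cut off two end blocks of length $m/64$. Cover $\sQ$ by boundedly many squares of side $1/16$, and for each of them fix the two intermediate points on the straight line through its centre. By Jensen's inequality, $\log\sZ_{0,m}$ is at least the average of the sum of the three free energies, over unit intervals (in the units of $\sZ$) at these points. The three parabolas add up to $(y-x)^2+O(1)$. The height unit of an end block is $1/4$, so it contributes a factor $CK_1^{1/4}$ to the expectation in (T2).

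The middle block enters only through its value at a given pair of points. Cutting it into $62$ blocks in the same way bounds its negative exponential moment of order $4$ by $CK_1^{62}$. This gives uniform integrability. By Lemma \ref{lem:crude}(1), its negative exponential moment of order $1$ is then at most an absolute constant. So the left side of (T2) is at most $CK_1^{1/2}\le K_1$.

\emph{(T3).} A path which leaves $[x-L,x+L]$ either moves by $0.9L$ during one of the two halves, or is at distance at least $0.1L$ from $x$ at time $m/2$. Arguing as for (T1), and using only (T1) and (T3) at scale $m/2$, we get
\[
\E\exp\big(2^{1/3}\sup_\sQ\cH_m^L\big)\le CK_1^2K_2\exp(-0.9\cdot2^{2/3}L).
\]
Raise this to the power $2^{-1/3}$. Since $0.9\cdot2^{1/3}>1$, (T3) follows if $K_2$ is large.
\end{proof}

\subsection{Comparison with the stochastic heat equation}
By \cite{AKQ} and Lemma \ref{lem:unit}, for fixed $m$ the kernel $\sZ_{0,m}$ converges in distribution as $\beta\to0$, uniformly on compact sets, to the fundamental solution of
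\[
\partial_t\mathcal Z=\tfrac12\partial_x^2\mathcal Z+2\mathcal Z\dot W .
\]
Let $\cH_m^0$ be the corresponding continuum sheet, normalized by $\pi_0$. We need two facts about it.

First, $\cH_m^0\Rightarrow\cL_1$ uniformly on compact sets as $m\to\infty$, by Wu's theorem \cite{Wu}.

Second, the field $\cH_m^0+(y-x)^2$ is stationary and symmetric in its two variables. Uniformly in $m\ge1$, its values have tails $e^{-ca^{3/2}}$ \cite{CG1,CG2}. The same holds for its increments over distance $r\le1$, divided by $\sqrt r$ \cite[Theorem 1.3]{CGH}. By chaining, $\cH_m^0$ satisfies (T1) and (T2) with an absolute constant, for every $m$ and every $\La$.

Fix a small $\ep_0$. Choose a dyadic $N_0$ with $\log N_0\ge\La_0^{5/8}$, so large that the distance $e^+$ between $\cH_m^0$ and $\cL_1$ is at most $\ep_0/2$ for $m\ge\ep_0N_0$. This is possible because pairings are $1$-Lipschitz in the kernel, uniformly in the data. Then choose $\beta_0$ so that for $\beta\le\beta_0$, with the triple $\pi_0$,
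\begin{equation}\label{eq:start}
\begin{gathered}
\text{the distance $e^+$ between $\cH_m$ and $\cL_1$ is at most $\ep_0$ for dyadic }m\in[\ep_0N_0,N_0],\\
\text{and (T) holds for $(\pi_0,\La_0)$ at all dyadic scales }m\in[1,N_0].
\end{gathered}
\end{equation}
Only finitely many scales are involved here. Lemma \ref{lem:unit} provides the uniform integrability needed for (T1) and (T2), and its Gaussian bound handles squares far from the diagonal. It also gives (T3) at $m=1$. The last step in the proof of Lemma \ref{lem:model} carries (T3) to the other scales.

\subsection{The induction}
Let $\ep_k=4^{-k}\ep_0$, with corresponding $\La_k,M_k,R_k$, and let $N_{k+1}=M_kN_k$. Then $\log N_k\ge\La_k^{5/8}$ for all $k$. We construct triples $\pi_k$ with the following properties for all $k\ge0$ and all dyadic $m\in(N_k,N_{k+1}]$.
\begin{enumerate}
\item[(a)] (T) holds at scale $m$ for $(\pi_k,\La_k)$.
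\item[(b)] The distance between $\pi_{k+1}$ and $\pi_k$ at scale $N_k$ is at most $C\ep_kM_k^{1/100}$.
\item[(c)] With the triple $\pi_{k+1}$, the pairings of $\cH_m$ and $\cL_1$ on windows of length $\frac32R_k$ are at distance at most $\ep_{k+1}(N_{k+1}/m)^{1/10}$.
\end{enumerate}

Suppose this has been done for all indices below $k$. A scale $m\in[\ep_kN_k,N_k]$ lies in $(N_{j-1},N_j]$ for some $j\ge k-C\La_k^{1/4}$, where for $j=0$ we use \eqref{eq:start}. For such $j$ we have $\ep_j\le M_k^C\ep_k$ and $\La_j/\La_k=1-o(1)$, and so also $R_j/R_k=1-o(1)$. In particular the hypothesis of Lemma \ref{lem:model} holds with $T=2$.

If $j<k$, changing the triple from $\pi_j$ to $\pi_k$ adds at most $\La_k^C\ep_jM_j^{1/100}$ to the distance in (c), by Lemma \ref{lem:theta}. On the other hand $\ep_k(N_k/N_j)^{1/10}\ge\ep_jM_j^{1/10}/4$. Hence $X=X^{\pi_k,N_k}$ satisfies
\[
e(X,\cL;s)\le\ep_ks^{-1/10}\qquad\text{for dyadic }s\in[\sqrt{\ep_k},1].
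\]
Apply Lemma \ref{lem:model} successively with $T=2,4,\dots,M_k$. This gives (a), and shows that $X$ is a close model with horizon $M_k$. Let $\theta$ be given by Theorem \ref{thm:step}, and put
\[
\pi_{k+1}=\Big(v_k+\theta_0\sigma_kN_k^{-2/3},\ \ \sigma_k(1+\theta_1)(1+\theta_2)^{1/3},\ \ \chi_k(1+\theta_2)^{2/3}\Big).
\]
This change of units turns $\cL^\theta$ into $\cL$. So (b) and (c) follow from Theorem \ref{thm:step}, and the induction is complete. None of the estimates depends on $\beta\le\beta_0$.

\subsection{Passage to the limit}
By (b) the triples converge to a limit $(v_\infty,\sigma_\infty,\chi_\infty)$, which is within $\sqrt{\ep_k}$ of $\pi_k$ at all scales up to $N_{k+1}$. Define
\[
F(\beta)=\lambda(\beta)+v_\infty/n_\beta,\qquad\sigma(\beta)=\sigma_\infty n_\beta^{-1/3},\qquad\chi(\beta)=\chi_\infty n_\beta^{-1/6}.
\]
With the limiting triple, (T) gives for all dyadic $m\ge1$
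\begin{equation}\label{eq:tails}
\E e^{\frac12\sup_\sQ(\cH_m+|y-x|)}\le C,\qquad\E e^{-\frac12\inf_\sQ\cH_m}\le C\quad\text{if }\sQ\subset\{|y-x|\le10\}.
\end{equation}

Let $\beta=\beta_n$ be as in the theorem. Then $n/n_\beta\ge n^c$, so powers of $\log n$ vanish after scaling. This applies in particular to the prefactor in $\sZ$. The field $X^{(n)}$ has independent increments and satisfies the reverse triangle inequality exactly. We claim that
\begin{equation}\label{eq:short}
\lim_{\eta\to0}\limsup_{n\to\infty}\P\big(\inf X_{s,t}^{(n)}(x,y)<-\eta^{1/4}\big)=0,
\end{equation}
where the infimum is over arguments in a fixed bounded set with $\eta\le t-s\le3\eta$ and $|x-y|\le\eta^{2/3}$.

To see this, cut the time interval into aligned dyadic blocks, at most two of each length, and two remainders of fewer than $n_\beta$ steps. Let the longest block carry the whole displacement. By \eqref{eq:tails} and a union bound, with probability tending to $1$ as $\eta\to0$, each block of length about $2^{-j}\le3\eta$ contributes at least $-Cj2^{-j/3}$. By Lemma \ref{lem:unit}(2) and a union bound, the remainders contribute at least $-C\log n$ before scaling. This proves \eqref{eq:short}.

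Fix rational $s<t$ and finitely supported $f,g$. By \eqref{eq:short} and the triangle inequality, $\pr{f,X_{s,t}^{(n)},g}$ lies, up to $2\eta^{1/4}$ and with high probability, between the pairings over a slightly shorter and a slightly longer interval. We can choose both intervals to be unions of equal dyadic blocks of length about $\eta$. Apply Lemma \ref{lem:crude}(1) to each of them, at the step $k$ of the induction which covers its length, and note that $k\to\infty$. Letting $\eta\to0$ we get $\pr{f,X_{s,t}^{(n)},g}\Rightarrow\pr{f,\cL_{s,t},g}$. By (L4), $X^{(n)}\Rightarrow\cL$ jointly at rational arguments.

In the same way, every value of $X^{(n)}$ on a compact set lies, up to $2\eta^{1/4}$, between two values at nearby points of a finite rational grid. Since $\cL$ is continuous, the convergence is uniform on compact sets.

Finally, the convergence determines $F,\sigma,\chi$, so they do not depend on $\ep_0$. As $\ep_0$ can be arbitrarily small, the limiting triple tends to $\pi_0$ when $\beta\to0$. This gives the stated asymptotics. \qed

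\section{Proof of Theorem \ref{thm:tw}}\label{sec:tw}
Choose $t\in(1,2]$ so that $tn/n_\beta$ is dyadic. By the triangle inequality,
\[
X_{0,1}^{(n)}(0,y)\le X_{0,t}^{(n)}(0,y)-X_{1,t}^{(n)}(y,y).
\]
Cut $[0,1]$ and $[1,t]$ into dyadic blocks and remainders, as in the proof of \eqref{eq:short}. The height units of the blocks decrease geometrically. So H\"older's inequality, \eqref{eq:tails} and Lemma \ref{lem:unit}(2) give
\[
\E\exp\big(-cX_{0,1}^{(n)}(0,0)\big)\le C,\qquad\E\exp\Big(c\sup_{j\le y\le j+1}X_{0,1}^{(n)}(0,y)\Big)\le Ce^{-c|j|}.
\]
Thus $X_{0,1}^{(n)}(0,0)$ and $\sup_yX_{0,1}^{(n)}(0,y)$ have bounded exponential moments, and the near maximizers are tight. Also, $\log Z_n$ differs from $\max_l\log Z(0,0;n,l)$ by at most $\log(n+1)$.

The variable $\cL_1(0,0)$ has law $\mathrm{TW}_{\rm GUE}$, and $\max_y\cL_1(0,y)$ has the law of $2^{-2/3}\mathrm{TW}_{\rm GOE}$ \cite{Joh}. Part 1 now follows from Theorem \ref{thm:main}.

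The maximizer of $\cL_1(0,\cdot)$ is almost surely unique \cite{CH}. The endpoints at which $X^{(n)}_{0,1}(0,\cdot)$ is more than $\eta$ below its maximum have polymer probability at most $(n+1)\exp(-\eta\sigma n^{1/3})$, which tends to $0$. This proves part 2. \qed

\appendix
\section{Appendix: Regularity of landscape profiles}
The proof below uses last passage across the Airy line ensemble, as in \cite{SV}, and the idea of pulling the lines apart from \cite{Da}. A different quantitative comparison with Brownian motion is proved in \cite{TS}. We write $\mathbf W$ for Wiener measure.

\begin{theorem}\label{thm:reg}
Let $A$ be large, and let $f,\tilde f$ be supported in $[-A,A]$.
\begin{enumerate}
\item If $f-\eta\le\tilde f\le f+\eta$, the laws of $f\cL_1$ and $\tilde f\cL_1$ on $[-A,A]$ are within $A^C\eta+e^{-A}$ in total variation.
\item The increments of $f\cL_1$ on $[0,1]$ lie in a Borel set $E$ with probability at most $e^{A^C}\mathbf W(E)+e^{-A}$.
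\end{enumerate}
\end{theorem}
\begin{proof}
Translate $[-A,A]$ to $[0,2A]$. We work with scaled Brownian last passage percolation on a large finite number of lines, since both statements are preserved under weak limits. We use two facts from \cite[Sections 4 and 5]{DOV}.
\begin{itemize}
\item Passage values are unchanged when the Brownian lines are replaced by their melon $\cA_1>\cA_2>\cdots$. The melon consists of non-intersecting Brownian motions and converges to the parabolic Airy line ensemble.
\item Let $G_k(x,z)$ be the passage value in the melon from $x$ to the point $z$ on line $k$. For fixed $z$, the difference $\cA_k(z)-G_k(x,z)$ is a sum of $k$ increments, over disjoint subintervals of $[z-x,z]$, of the top $k$ lines of the reversed melon $\cA^*$. The ensemble $\cA^*$ has the same law as $\cA$.
\end{itemize}

\noindent\textbf{Step 1: Reduction to $k$ lines.}
Let $k=\lceil A^{100}\rceil$. With probability at least $1-e^{-2A}$ the following \emph{good event} holds:
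\begin{itemize}
\item the top $k+1$ lines of $\cA$ and $\cA^*$ have $\frac25$-H\"older constant at most $A^2$ on $[-5A,5A]$;
\item $\cA_k(0)\le-ck^{2/3}$;
\item $G_1(x,y)\ge-A^3$ for $x,y\in[0,2A]$.
\end{itemize}
For the first item, non-intersection is a convex constraint on a Gaussian measure. Centered increments of every line are therefore sub-Gaussian with the Brownian variance \cite{Ha}, an observation of \cite{Wu2}. Their means converge to increments of $-y^2$, and chaining applies. For the second item, the number of Airy points above $-a$ is a sum of independent Bernoulli variables with mean $O(a^{3/2})$. The third item follows from (L1).

The difference $G_k(x,z)-\cA_k(z)$ is nondecreasing in $z$, so we may bound it at $z=2A$. On the good event, a path which visits line $k$ during $[-1,2A]$ thus has value at most $-ck^{2/3}+A^3+CA^{12/5}k^{3/5}<-A^3$. Such a path is not optimal. Hence the profile on $[0,2A]$ is $\Xi_1(G,\cA)$, defined as follows. Start from
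\[
\Xi_i(-1)=G_i:=\sup_x\{f(x)+G_i(x,-1)\},\qquad i\le k.
\]
Let $\Xi_k$ follow the increments of $\cA_k$. For $i<k$ let $\Xi_i$ follow those of $\cA_i$, reflected upwards off $\Xi_{i+1}$. The vector $G$ is determined by $\cA$ before time $-1$.

\smallskip\noindent\textbf{Step 2: Two tools.}
Suppose $\|G-\tilde G\|_\infty\le\eta$, and let $w$ be a driving path. There is an adapted $v$ with $v(-1)=0$ such that
\begin{equation}\label{eq:control}
\Xi(\tilde G,w+v)=\Xi(G,w)\quad\text{after time }0.
\end{equation}
Each $\dot v_i$ equals $\pm k\eta$ on one subinterval of $[-1,0]$ and vanishes elsewhere. Indeed, treat the lines in the order $k,k-1,\dots,1$, allowing time $1/k$ for each. Once the lower coordinates agree, push coordinate $i$ towards its partner until they meet. Reflection off a common barrier only reduces their distance, and the distances of the higher coordinates stay at most $\eta$ in the meantime.

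Next, let $u_1\ge\dots\ge u_k\ge0$ be an adapted shift with bounded derivative, vanishing outside a fixed interval. Given the rest of the ensemble, the top $k$ lines on this interval are Brownian bridges conditioned not to meet each other or $\cA_{k+1}$. The shift preserves this constraint. So Girsanov's theorem gives, for $\Phi\ge0$,
\begin{equation}\label{eq:girs}
\E\Phi(\cA)\ge\E\big[\Phi(\cA+u)\,\mathcal D\big],\qquad\mathcal D=\exp\Big(-\frac12\sum_i\int\dot u_i\,d\cA_i-\frac14\sum_i\int\dot u_i^2\Big).
\end{equation}

\smallskip\noindent\textbf{Step 3: Proof of part 1.}
We may assume $\eta\le1$. Let $\zeta$ be the trapezoid which equals $1$ on $[0,2A]$ and $0$ outside $[-1,2A+1]$. Put $u_i=2k\eta(k+1-i)\zeta$. Take $v$ from \eqref{eq:control} for $w=\cA+u$, and bring it back to $0$ linearly on $[2A,2A+1]$. Then $|v_i|\le k\eta\zeta$, so both $u$ and $u+v$ are allowed in \eqref{eq:girs}.

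Their derivatives are piecewise constant with boundedly many pieces on each line. So $|\log\mathcal D|\le A^C\eta$ on the good event. Hence the laws of $\cA+u$ and $\cA+u+v$ are both within $A^C\eta+e^{-2A}$ of the law of $\cA$ in total variation. Since $\Xi_1(G,\cA+u)=\Xi_1(\tilde G,\cA+u+v)$ on $[0,2A]$, part 1 follows.

\smallskip\noindent\textbf{Step 4: Proof of part 2.}
Apply \eqref{eq:girs} with the deterministic trapezoidal shift which lifts line $i$ by $(k+1-i)A^{10}$ on $[-1,2A+1]$. This leaves the increments on that interval unchanged, and $\mathcal D\ge e^{-A^C}$ on the good event. After the shift the boundary values are so far apart that independent bridges satisfy the constraint with probability at least $1/2$. On $[-1,2A]$ these bridges have density at most $e^{A^C}$ with respect to Brownian motions. The vector $G$ is still a function of the past.

Thus, at the price of a factor $e^{A^C}$, we may take $G$ to be deterministic and the driving paths to be independent Brownian motions, restricted to the event that their H\"older constants are at most $A^2$. On this event, replacing $G_i$ by $\max(G_i,G_1-A^C)$ does not change $\Xi_1$.

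Now give line $k$ drift $1$, and start the system with independent exponential gaps of the stationary rate. By the Brownian Burke theorem \cite{OY}, its top coordinate is a Brownian motion with drift $1$. With probability at least $1/2$ the stationary initial vector, aligned at $G_1$, is within $A^C$ of $G$. We can then steer one system onto the other by \eqref{eq:control}. On the H\"older event the Girsanov densities for this control, and for inserting and removing the drift, are at most $e^{A^C}$. This proves part 2.
\end{proof}

\begin{corollary}\label{cor:brown}
Let $n$ be large, $A\ge\log^2n$ and $t\in[1/n,n]$. Let $f$ be supported in $[-n,n]$, and let $J\subset[-n,n]$ have length $n^{-10}$. Then the law of the increments of $f\cL_t$ on $J$ is at most $e^{A^C}\mathbf W$ plus a measure of mass $e^{-A}$.
\end{corollary}
\begin{proof}
Let $\ell=n^{-15}$. Repeat the proof of Lemma \ref{lem:conf}, using (L1) with errors of size $CA$ in place of (H3). With probability at least $1-e^{-2A}$, the geodesics from $[-n,n]$ to $J$ are within $CA\ell^{2/3}$ of $J$ at time $t-\ell$. Condition on $f\cL_{t-\ell}$, restrict it to this window, and apply Theorem \ref{thm:reg}(2) in units of $\ell$.
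\end{proof}

\section{Appendix: Bounds on the diffusive scale}
Write $\sZ=\sZ_{0,1}$ and $p=\E\sZ$. Let $\sZ^L$ be the contribution of the paths which leave $[x-L,x+L]$.

\begin{lemma}\label{lem:unit}
The following hold uniformly in small $\beta$ and in unit squares $\sQ$, where $d=\min_\sQ|x-y|$.
\begin{enumerate}
\item $\E\sup_\sQ\sZ\le Ce^{-cd^2}$, and $\sZ$ is tight for uniform convergence on compact sets as $\beta\to0$.
\item If $d\le1/\beta$ then $\E\sup_\sQ(\sZ/p+p/\sZ)\le C$. Also $\E Z\cdot\E Z^{-1}\le C$ for $Z=Z(0,0;r,0)$ and even $r\le n_\beta$.
\item $\E\sup_\sQ(\sZ^L)^{1/2}\le Ce^{-cL^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $d\le1/\beta$. Tilt the walk so that its mean displacement matches the centre of $\sQ$. This does not change $\sZ/p$, and makes $p$ of order one on $\sQ$. The transition probabilities $P_j$ of the tilted walk satisfy, for even $a$,
\[
\|P_j\|_\infty\le\frac C{\sqrt{1+j}},\qquad\|P_j-P_j(\cdot+a)\|_\infty\le\frac{C|a|}{1+j},\qquad\|P_j-P_j(\cdot+a)\|_2^2\le\frac{C|a|^{1/2}}{(1+j)^{3/4}}.
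\]
The weights $w=e^{\beta\xi-\lambda(\beta)}$ satisfy $\|w-1\|_q\le C_q\beta$. As in \cite{AKQ,CSZ}, expand $\sZ$ as a multilinear polynomial in the variables $w-1$. By hypercontractivity, its squared $L^q$ norm is at most the sum of the squared coefficients, with those of degree $k$ multiplied by $(C_q\beta^2)^k$. In each term bound the kernel across the longest time gap by its supremum, and sum the others. Since $\beta^2\sqrt{n_\beta}\le C$, degree $k$ contributes at most $C^k/\sqrt{k!}$. The same computation applies to differences. We get $\|\sZ\|_q\le C$ and, at lattice points,
\begin{equation}\label{eq:holder}
\|\sZ(x,y)-\sZ(x',y')\|_q\le C_q(|x-x'|+|y-y'|)^{1/4}.
\end{equation}
Kolmogorov's criterion gives tightness and the bound on $\sZ/p$. This proves part 1 for $d\le1/\beta$. For $d>1/\beta$, bound the supremum by the sum over the $O(\beta^{-4})$ lattice points of $\sQ$.

For the negative moment put $w'=\max(w,0.9)/\E\max(w,0.9)$ and $w''=1+6(w'-1)$. Then $w''\ge0$ for small $\beta$. Let $\sZ',\sZ''$ be the corresponding kernels. The estimates above apply to $\sZ''$. By the Paley--Zygmund inequality and \eqref{eq:holder}, on a square of small fixed size $Y=\inf\sZ''$ satisfies $\E\sqrt Y\ge c$.

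Let $\mathsf T$ be the operator which averages over resampling each site independently with probability $5/6$. Then $\sZ'=\mathsf T\sZ''$, and so $\inf\sZ'\ge\mathsf TY$. Reverse hypercontractivity on arbitrary product spaces \cite{MOS} states that $\|\mathsf TY\|_{-2}\ge\|Y\|_{1/2}$. Hence $\E\sup_\sQ(\sZ')^{-2}\le C$.

Finally $\sZ\ge\sZ'\prod\min(1,w/w')$, where the product is over the $O(n_\beta^2)$ accessible sites. Each factor has negative second moment at most $1+Ce^{-c/\beta}$. The Cauchy--Schwarz inequality gives the bound on $p/\sZ$. The bound for $Z(0,0;r,0)$ is the same argument at a single point.

Part 3 follows from part 1 if $d\ge L/2$, and from a first moment bound summed over lattice points if $1/\beta<d<L/2$. In the remaining case we use that point-to-point polymer measures are stochastically increasing in their endpoints, as one sees by exchanging paths where they meet. So $\sup_\sQ\sZ^L/\sZ$ is at most the sum of $\sZ^{L-2}/\sZ$ at two corners of $\sQ$. At a corner,
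\[
\E\big[\sZ^{L-2}/\sZ\big]\le\E\big[(\sZ^{L-2}/\sZ)^{1/2}\big]\le\big(\E\sZ^{L-2}/p\big)^{1/2}\big(\E\,p/\sZ\big)^{1/2}\le Ce^{-cL^2},
\]
by the Gaussian bound for the random walk bridge. The Cauchy--Schwarz inequality and part 1 complete the proof.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $N$ be large and $\beta$ small. With probability at least $1-\exp(-N^{1/20})$, for all integers $0\le l<m<r\le N$ and all $|x|,|y|\le N$,
\[
\log\sZ_{l,r}(x,y)=\sup_z\big\{\log\sZ_{l,m}(x,z)+\log\sZ_{m,r}(z,y)\big\}+O(N^{1/10}).
\]
\end{lemma}
\begin{proof}
If $N\ge\beta^{-1/10}$, the integral over $z$ is a sum of at most $N^C$ terms, with mesh at least $N^{-C}$. The error is then $O(\log N)$ deterministically.

Let $N<\beta^{-1/10}$ and put $a=N^{1/10}$. By Lemma \ref{lem:unit} and a union bound, with the stated probability every unit time kernel satisfies
\[
e^{-a}\le\sZ/p\le e^a\ \text{ on }[-N^3,N^3]^2,\qquad\sZ(x,y)\le e^{a+|x|-c(x-y)^2}\ \text{ everywhere.}
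\]
Paths which are outside $[-N^3,N^3]$ at some integer time then contribute at most $e^{-cN^5}$, both to the partition function and to the product at any given $z$. The straight line contributes at least $e^{-CN^2}$. So we may restrict to paths which are in this interval at all integer times.

On this range $p$ changes by a bounded factor when one argument moves by $N^{-3}$. Hence the restricted product $\sZ_{l,m}(x,z)\sZ_{m,r}(z,y)$ changes by a factor at most $Ce^{4a}$ when $z$ moves by $N^{-3}$. Its integral therefore lies between $cN^{-3}e^{-4a}$ and $2N^3$ times its supremum.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKQ0} T.~Alberts, K.~Khanin, J.~Quastel. Intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Phys. Rev. Lett.} 105 (2010).
\bibitem{AKQ} T.~Alberts, K.~Khanin, J.~Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42 (2014).
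\bibitem{ACQ} G.~Amir, I.~Corwin, J.~Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem{BBS} M.~Bal\'azs, O.~Busani, T.~Sepp\"al\"ainen. Non-existence of bi-infinite geodesics in the exponential corner growth model. \emph{Forum Math. Sigma} 8 (2020).
\bibitem{Bo} E.~Bolthausen. Exact convergence rates in some martingale central limit theorems. \emph{Ann. Probab.} 10 (1982).
\bibitem{BCR} A.~Borodin, I.~Corwin, D.~Remenik. Log-gamma polymer free energy fluctuations via a Fredholm determinant identity. \emph{Comm. Math. Phys.} 324 (2013).
\bibitem{BSS} O.~Busani, T.~Sepp\"al\"ainen, E.~Sorensen. The stationary horizon and semi-infinite geodesics in the directed landscape. \emph{Ann. Probab.} 52 (2024).
\bibitem{CSZ} F.~Caravenna, R.~Sun, N.~Zygouras. Polynomial chaos and scaling limits of disordered systems. \emph{J. Eur. Math. Soc.} 19 (2017).
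\bibitem{CG1} I.~Corwin, P.~Ghosal. Lower tail of the KPZ equation. \emph{Duke Math. J.} 169 (2020).
\bibitem{CG2} I.~Corwin, P.~Ghosal. KPZ equation tails for general initial data. \emph{Electron. J. Probab.} 25 (2020).
\bibitem{CGH} I.~Corwin, P.~Ghosal, A.~Hammond. KPZ equation correlations in time. \emph{Ann. Probab.} 49 (2021).
\bibitem{CH} I.~Corwin, A.~Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195 (2014).
\bibitem{Da} D.~Dauvergne. Wiener densities for the Airy line ensemble. \emph{Proc. Lond. Math. Soc.} 129 (2024).
\bibitem{DOV} D.~Dauvergne, J.~Ortmann, B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).
\bibitem{DZ} D.~Dauvergne, L.~Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.
\bibitem{GH} S.~Ganguly, M.~Hegde. Optimal tail exponents in general last passage percolation via bootstrapping and geodesic geometry. \emph{Probab. Theory Related Fields} 186 (2023).
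\bibitem{GJ} P.~Gon\c calves, M.~Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem{Ha} G.~Harg\'e. A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces. \emph{Probab. Theory Related Fields} 130 (2004).
\bibitem{Joh} K.~Johansson. Discrete polynuclear growth and determinantal processes. \emph{Comm. Math. Phys.} 242 (2003).
\bibitem{Jo} M.~Joseph. An invariance principle for the stochastic heat equation. arXiv:1706.05564.
\bibitem{KQ} A.~Krishnan, J.~Quastel. Tracy--Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder. \emph{Ann. Appl. Probab.} 28 (2018).
\bibitem{MQR} K.~Matetski, J.~Quastel, D.~Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).
\bibitem{MOS} E.~Mossel, K.~Oleszkiewicz, A.~Sen. On reverse hypercontractivity. \emph{Geom. Funct. Anal.} 23 (2013).
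\bibitem{Na} M.~Nakashima. Free energy of directed polymers in random environment in $1+1$-dimension at high temperature. \emph{Electron. J. Probab.} 24 (2019).
\bibitem{NQR} M.~Nica, J.~Quastel, D.~Remenik. One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} 8 (2020).
\bibitem{OY} N.~O'Connell, M.~Yor. Brownian analogues of Burke's theorem. \emph{Stochastic Process. Appl.} 96 (2001).
\bibitem{QS} J.~Quastel, S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{Ra} J.~Ransford. Universality of directed polymers in the intermediate disorder regime. arXiv:2304.04871.
\bibitem{SV} S.~Sarkar, B.~Vir\'ag. Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition. \emph{Ann. Probab.} 49 (2021).
\bibitem{Se} T.~Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. \emph{Ann. Probab.} 40 (2012).
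\bibitem{TS} P.~Tassopoulos, S.~Sarkar. Quantitative Brownian regularity of the KPZ fixed point with arbitrary initial data. arXiv:2509.19415.
\bibitem{Vi} B.~Vir\'ag. The heat and the landscape I. Preprint, 2020.
\bibitem{Wu} X.~Wu. The KPZ equation and the directed landscape. Preprint, 2023.
\bibitem{Wu2} X.~Wu. Applications of optimal transport to Dyson Brownian motions and beyond. Preprint.
\bibitem{Zh} X.~Zhang. Convergence from the log-gamma polymer to the directed landscape. Preprint, 2025.
\end{thebibliography}
\end{document}
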